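\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Trace}{{\rm Trace}}
\newcommand{\wh}{\widehat}

\title[The cokernel of the cooling map]
{The cokernel of the cooling map in Hilbert space: \\
the Nyman--Beurling distance and the global trace formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

In the spectral realization of Connes \cite{Co}, and in its
cohomological form due to Connes, Consani and Marcolli \cite{CCM}, the
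zeros of an $L$-function are found in a cokernel. For the Riemann zeta
function the map in question is the summation
\begin{equation}\label{E}
E\psi(u)=u^{1/2}\sum_{n\ge1}\psi(nu),
\end{equation}
which \cite{CCM} identifies with the cooling morphism of the
Bost--Connes endomotive. In spaces of rapidly decreasing functions its
cokernel $H^1$ carries a scaling action whose spectrum is the set of
zeros, wherever these lie (see also \cite{Me}). In Hilbert space the
range of $E$ is dense, and the cokernel is seen only as the defect left
by a cutoff. Two asymptotic formulas have been proposed for this defect,
each of which implies the Riemann hypothesis. One is the conjectured law
of decay of the Nyman--Beurling distance. The other is the global trace
formula on the adele class space.

The Riemann hypothesis for Dirichlet $L$-functions was proved by
Alp\"oge and Claude in November 2026 (Theorem \ref{RH} below). To pass
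from it to either formula one has to approximate $1/\zeta$ on the
critical line with the best possible error, without knowing how closely
the zeros cluster. To our knowledge this had not been done. In this
paper we prove both formulas.

\smallskip

The Nyman--Beurling distance $d_N$ is the distance in $L^2(0,\infty)$
from the characteristic function of $(0,1]$ to the span of the
fractional parts $\{1/nu\}$, $n\le N$. Up to normalization and the term
due to the pole, these are the images under $E$ of the first $N$ dilates
of that characteristic function. Equivalently,
\begin{equation}\label{dN}
d_N^2=\inf_D\ \frac1{2\pi}\int_\R
\big|1-\zeta D(\tfrac12+it)\big|^2\frac{dt}{\frac14+t^2},
\end{equation}
where $D$ runs over Dirichlet polynomials of length $N$. B\'aez-Duarte
\cite{BD} showed that $d_N\to0$ is equivalent to the Riemann hypothesis.
We prove (Theorem \ref{NB}) that
\begin{equation}\label{NBintro}
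d_N^2\sim\frac1{\log N}\sum_\rho\frac{m_\rho^2}{|\rho|^2},
\end{equation}
where $\rho$ runs over the distinct zeros and $m_\rho$ is the
multiplicity.

This is the conjecture of B\'aez-Duarte, Balazard, Landreau and Saias
\cite{BBLS}, in the form which takes multiplicities into account (see
\cite{BCF}). The lower bound is due to Burnol \cite{Bu}, improving on
\cite{BBLS}. The best upper bound we know under the Riemann hypothesis is
$d_N^2\ll(\log\log N)^{5/2+\epsilon}(\log N)^{-1/2}$, due to Balazard and
de Roton \cite{BR}, so that even the order of magnitude was open. Bettin,
Conrey and Farmer \cite{BCF} obtained \eqref{NBintro} under the further
hypothesis $\sum_{|\Im\rho|\le T}|\zeta'(\rho)|^{-2}\ll T^{3/2-\delta}$,
which includes the simplicity of all the zeros.

\smallskip

The global trace formula concerns the projection $Q_\Lambda$ on the
functions of adele classes which are localized, together with their
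Fourier transform, in $|x|\le\Lambda$. We prove (Theorem \ref{global})
that over $\Q$ the scaling action $\vartheta$ satisfies
$$
\Trace(Q_\Lambda\vartheta(h))=2h(1)\log\Lambda-\wh h(0)-\wh h(1)
+\sum_v\int'_{\Q_v^*}\frac{h(u^{-1})}{|1-u|}\,d^*u+o(1).
$$
In positive characteristic Connes proved that such a formula is
equivalent to the Riemann hypothesis (\cite{Co}, \S VIII, Theorem 5).
There the two cutoffs commute and each $L$-function has finitely many
zeros. Over $\Q$ neither is true. At the end of the same section Connes
defines the cutoff by the prolate spheroidal functions of index at most
$4\Lambda^2$ and asserts the analogous statement, without proof. We use
this cutoff. Prolate functions also occur in the study of the Weil
quadratic form on a finite window \cite{CC}, \cite{ACL}. The spectral
limits considered there and in \cite{CCMo}, \cite{Su} are different from
ours.

\smallskip

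The method does not depend on the degree of the $L$-function. In
\cite{CCM}, \S7.4, the zeros of the $L$-function of a motive are expected
to form an absorption spectrum. We show that they do, and that
\eqref{NBintro} holds for them, when the $L$-function is entire and
satisfies the standard conjectures, including its own Riemann hypothesis.

\medskip

The paper is organized as follows. Section \ref{Sdiv} contains the common
tool, a way of dividing by an $L$-function within a given length. We
first multiply by an entire function which is close to $1$ and vanishes
at the zeros up to a large height. It has one factor for each zero.
Factors attached to distant zeros do not interact, so that their lengths
do not add up, and no lower bound for the gaps between zeros is needed.

Section \ref{SNB} proves \eqref{NBintro}. The polynomials of \cite{BR}
and \cite{BCF} are weighted partial sums of $1/\zeta$. Ours has the
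M\"obius coefficients only up to a power of $\log N$. Beyond that point
its coefficients are the values of a smooth function, so that high zeros
are never resolved.

Section \ref{Strace} proves the trace formula, and Section \ref{Smot}
treats motives.

We use the theorem of Alp\"oge and Claude only through its statement.
Without it, our results are implications from the Riemann hypothesis.
For other $L$-functions they remain conditional. We do not prove that the
zeros are simple, and we do not treat the semilocal problem of
\cite{CCM}, \S7.4.

\section{Division by an $L$-function}\label{Sdiv}

\subsection{Preliminaries}\label{prelim}

By an $L$-function we mean a Dirichlet series
$$
L(s)=\sum_n\lambda(n)n^{-s}=\prod_pL_p(s),\qquad
L_p(s)=\prod_{j=1}^d(1-\alpha_{p,j}p^{-s})^{-1},\quad|\alpha_{p,j}|\le1,
$$
together with a factor
$L_\infty(s)=q^{s/2}\prod_{j=1}^d\Gamma_\R(s+\kappa_j)$, where
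$\Re\kappa_j\ge0$. We require that $(s(s-1))^rL_\infty(s)L(s)$ be entire
of order one, $r$ being the order of the pole of $L$ at $1$. We also
require that
$$
L_\infty(s)L(s)=\epsilon\,L_\infty^\vee(1-s)L^\vee(1-s),\qquad
L^\vee(s)=\overline{L(\bar s)},\quad|\epsilon|=1.
$$
The Riemann hypothesis for $L$ says that all zeros of this entire
function are of the form $\rho=\frac12+i\gamma$ with $\gamma$ real.

\begin{The}[Alp\"oge--Claude \cite{AC}, see \cite{Ba}]\label{RH}
The Riemann hypothesis holds for $\zeta(s)$ and for the $L$-function of
every primitive Dirichlet character.
\end{The}

\emph{From now on $L$ is a fixed $L$-function satisfying the Riemann
hypothesis.} Sums over $\gamma$ run over distinct ordinates, and
$m_\gamma$ is the multiplicity. We put
$$
Z(z)=L(\tfrac12+z),\qquad \wh f(z)=\int_\R f(x)e^{-zx}dx ,
$$
and we write $t$ for the imaginary part of $s$ or $z$. Let $\mu_L(n)$ be
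the coefficients of $1/L$ and $M_X(s)=\sum_{n\le X}\mu_L(n)n^{-s}$.

We need the following standard estimates. First,
\begin{equation}\label{count}
n(t):=\sum_{|\gamma-t|\le1}m_\gamma\ll\log(|t|+2).
\end{equation}
Next, if $|\Re z|\le\frac14$ and $z$ is at distance at least
$\varepsilon\in(0,\frac12]$ from all the $i\gamma$, then
\begin{equation}\label{lower}
|Z(z)|^{-1}\le\exp\big(C\log(|t|+2)\log(1/\varepsilon)\big).
\end{equation}
Both follow from \cite{IK}, Proposition 5.7, the second by integrating
the formula for $L'/L$. Finally, for each $\theta>0$,
\begin{equation}\label{lind}
\begin{aligned}
(1-1/s)^rL(s)&\ll(1+|t|)^\theta &&(\Re s\ge\tfrac12),\\
1/L(s)&\ll(1+|t|)^\theta &&(\Re s\ge\tfrac12+\theta),\\
M_X(s)&\ll(X(1+|t|))^\theta &&(\Re s\ge\tfrac12).
\end{aligned}
\end{equation}
See \cite{IK}, Theorem 5.19 and Corollary 5.20. The last bound follows
from the second by Perron's formula.

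We fix a small $\eta>0$ and a large $R$ such that $\pm R$ are not
ordinates. The length $\ell$ then tends to infinity. We set
$$
\delta=R^{-1/4},\qquad T=\ell^2,\qquad H=\ell^4,\qquad
\varepsilon=\frac{(\log\ell)^3}{\ell},\qquad\Theta(z)=e^{z^2/T^2}.
$$
Constants may depend on $R$ and $\eta$, except those written $C_L$, which
depend only on $L$. A quantity is \emph{negligible} if it is
$O(\ell^{-A})$ for every $A$.

\subsection{The low zeros}

The finitely many zeros with $|\gamma|\le R$ produce the main terms.
Their treatment goes back to \cite{Bu} and to \cite{Co}, \S VIII.

Let $P_j$ be the orthonormal Legendre polynomials of $[0,1]$. On this
interval $\sum_{j<m}P_j^2\le m^2$, with equality at the endpoints. Given
$I=[x_I,x_I+\ell]$, define on all of $\R$ the functions
$$
e_{\gamma,j}(x)=\ell^{-1/2}P_j\Big(\frac{x-x_I}{\ell}\Big)e^{i\gamma x},
\qquad|\gamma|\le R,\quad0\le j<m_\gamma .
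$$
Their restrictions to $I$ are orthonormal up to $o(1)$. The transform
$\wh f$ vanishes to order $m_\gamma$ at $i\gamma$ exactly when
$\langle f,e_{\gamma,j}\rangle=0$ for all $j<m_\gamma$.

\begin{Lem}\label{low}
For every family $b=(b_{\gamma,j})$ there is a smooth function $c$,
supported in $[x_I+3\delta\ell,\,x_I+(1-3\delta)\ell]$, such that
$\langle c,e_{\gamma,j}\rangle=b_{\gamma,j}$ and the following hold.

1) For each fixed bounded continuous $W\ge0$,
$$
\frac1{2\pi}\int|\wh c(it)|^2W(t)\,dt\le(1+C_LR^{-1/5})
\sum_{\gamma,j}W(\gamma)|b_{\gamma,j}|^2+o(|b|^2).
$$

2) One has $\|c\|_1\ll\ell^{1/2}|b|$, and
$\wh c(it)\ll_A|b|(\ell|t|)^{-A}$ for $|t|\ge R$.
\end{Lem}

\begin{proof}
Let $0\le\omega\le1$ be smooth, supported in $[3\delta,1-3\delta]$, and
equal to $1$ on $[4\delta,1-4\delta]$. We look for $c=\sum c_\gamma$ with
$$
c_\gamma(x)=\omega\Big(\frac{x-x_I}\ell\Big)
\sum_j\alpha_{\gamma,j}e_{\gamma,j}(x).
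$$
Up to a negligible error, the matrix of the linear system for $\alpha$ is
block diagonal, with blocks
$G_\gamma=(\int\omega P_iP_j)_{i,j<m_\gamma}$. The matrix $1-G_\gamma$ is
positive. Its trace is at most $8\delta m_\gamma^2\le C_LR^{-1/5}$, by
\eqref{count}. So the system is solvable. Since $\omega^2\le\omega$,
$$
\|c_\gamma\|^2\le\langle G_\gamma\alpha_\gamma,\alpha_\gamma\rangle
\le(1+C_LR^{-1/5})\sum_j|b_{\gamma,j}|^2+o(|b|^2).
$$
Up to a phase, $\wh c_\gamma(it)$ is a combination of fixed Schwartz
functions of $\ell(t-\gamma)$, with coefficients
$\ell^{1/2}\alpha_{\gamma,j}$. Both assertions follow.
\end{proof}

\subsection{The high zeros}

For the remaining zeros we need only the right order of magnitude, but
uniformly in their positions.

\begin{Lem}\label{high}
For large $\ell$ there is an entire function $\Phi$, bounded in every
right half-plane, which vanishes to order at least $m_\gamma$ at
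$i\gamma$ for $R<|\gamma|\le H$ and has the following properties.

1) $|\Phi(z)|\le\ell^Ce^{\delta\varepsilon\ell}$ for
$|\Re z|\le\varepsilon$.

2) $|\Phi(z)-1|\le e^{-\sqrt\ell\,\Re z}$ for $\Re z\ge\frac14$.

3) $1-\Phi(it)$ is negligible for $|t|\le R$, and for all $j\in\Z$
$$
\int_j^{j+1}|1-\Phi(it)|^2dt\le C_L\frac{(1+|j|)^{1/2}}{\delta\ell}.
$$
\end{Lem}

\begin{proof}
By \eqref{count} there is $\beta>0$ with
$(1+\beta)^{2n(t)}\le C_L(1+|t|)^{1/4}$. Choose $p\ge0$ in the Gevrey
class of order $2$, supported in an interval
$[p_0,p_1]\subset(0,\infty)$, with $\int p=1$ and
$\int_0^\infty|p(x)-e^{-x}|dx\le\beta$. The transform of $e^{-x}$ on the
half-line is $1/(1+z)$. Hence
\begin{equation}\label{profile}
\wh p(0)=1,\qquad|1-\wh p(it)|\le1+\beta,\qquad
|\wh p(z)|\le\min\big(1,Ce^{-|z|^{1/2}/C}\big)
\max_{[p_0,p_1]}e^{-x\Re z}.
\end{equation}
Put $\ell_\gamma=\delta\ell/(C_0\log(|\gamma|+2))$. By \eqref{count} we
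can take $C_0$, depending only on $L$, so large that
\begin{equation}\label{budget}
p_1\sum_{|\gamma-t|\le1}m_\gamma\ell_\gamma\le\delta\ell\qquad(t\in\R).
\end{equation}
Define
$$
\Phi(z)=\prod_{R<|\gamma|\le H}
\big(1-\wh p(\ell_\gamma(z-i\gamma))\big)^{m_\gamma}.
$$
There are at most $\ell^5$ factors, and in each of them
$\ell^{3/4}\le\ell_\gamma\le\ell$. This gives 2) at once.

Let $|\Re z|\le\varepsilon$. Then
$\varepsilon\ell_\gamma\le(\log\ell)^3$. By \eqref{profile}, a factor with
$|\gamma-t|>1$ is $1+O(\exp(-\ell^{1/3}))$. The product of all such
factors therefore differs negligibly from $1$. Other factors occur only
if $|t|\le H+1$. By \eqref{budget} their product is at most
$2^{n(t)}e^{\delta\varepsilon\ell}$. This proves 1).

If $z=it$ with $|t|\le R$, all the ordinates in the product are at a fixed
positive distance from $t$, and the first part of 3) follows in the same
way. For general $t$ we apply the identity
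$1-\prod(1-a_i)=\sum_ia_i\prod_{k<i}(1-a_k)$ to the factors with
$|\gamma-t|\le1$. Up to a negligible error it gives
$$
|1-\Phi(it)|\le(1+\beta)^{n(t)}\sum_{|\gamma-t|\le1}
m_\gamma\,|\wh p(i\ell_\gamma(t-\gamma))| .
$$
Each $\wh p(i\ell_\gamma(t-\gamma))$ has square integral
$C_L/\ell_\gamma$. By the Cauchy--Schwarz inequality the integral in 3)
is at most $C_L(1+|j|)^{1/4}\log^3(|j|+2)/(\delta\ell)$.
\end{proof}

\subsection{The quotient}

The exponential type of $\Phi$ is much larger than $\ell$. In the thin
strip of Lemma \ref{high} 1), however, it grows as if its type were
$\delta\ell$. This is enough to localize the quotient.

Let $v$ be a measure of total variation $O(1)$, supported in
$[x_0,x_1]\subset[-\ell,\ell]$. Assume that $U=\wh v$ vanishes to order
$m_\gamma$ at $i\gamma$ for $|\gamma|\le R$. We consider two cases.
\begin{itemize}
\item[(I)] We put $M=0$ and $y_0=x_0-2\eta$. In this case, for $L=\zeta$,
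we also allow $Z$ to be replaced by the entire function
$(z-\frac12)\zeta(\frac12+z)$.
\item[(II)] We assume $x_0=0$, $x_1\ge3\delta\ell$, and that $v$ is the
Dirac mass at $0$ on $[0,3\delta\ell)$. We put $X=\ell^{100}$,
$M(z)=M_X(\frac12+z)$ and $y_0=\log X-2\eta$.
\end{itemize}
In both cases let $y_1=x_1+2\delta\ell$.

\begin{Pro}\label{div}
There is a smooth function $g$, supported in $[y_0,y_1+\eta]$, such that
for all $A$ and all real $t$
\begin{equation}\label{quot}
(Z\wh g)(it)=\big(\Theta\,(U\Phi-ZM)\big)(it)
+O_A\big(\ell^{-A}(1+|t|)^{-A}\big).
\end{equation}
One has $\|g^{(j)}\|_\infty\le\exp(C_j(\log\ell)^3)$ for every $j$. In
case {\rm(II)} one also has $|g(x)|+|g'(x)|\ll\ell^5e^{x/4}$.
\end{Pro}

\begin{proof}
The function $F=\Theta\,(U\Phi/Z-M)$ is holomorphic for $\Re w>0$. It has
no pole at the points $i\gamma$ with $|\gamma|\le H$. Set
$$
G(x)=\frac1{2\pi i}\int_{\Re w=\xi}F(w)e^{wx}dw ,
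$$
which is independent of $\xi>0$. Fix $\varrho\in C_c^\infty(0,\eta)$ with
$\int\varrho=1$, and put
$$
S_y(x)=\int_{x-y}^\infty\varrho,\qquad g=G\,(S_{y_1}-S_{y_0}).
$$
Taking $\xi=\varepsilon$ and using \eqref{lower} and Lemma \ref{high} 1)
gives the bound for $g^{(j)}$. In case (II), taking $\xi=\frac14$ and
using \eqref{lind} gives
$|G|+|G'|\ll T^{2+\theta}X^\theta e^{x/4}\ll\ell^5e^{x/4}$.

For $z=it$, Fubini's theorem gives
\begin{equation}\label{cauchy}
\wh{GS_y}(z)=\frac1{2\pi i}\int_{\Re w=\xi}
F(w)\,\wh\varrho(z-w)\,e^{(w-z)y}\frac{dw}{w-z}.
\end{equation}
Here
$$
\wh\varrho(z-w)\ll_A
e^{\eta\max(\Re w,0)}(1+|\Im w|)^A(1+|t|)^{-A},
$$
and the factor $(1+|\Im w|)^A$ costs only a power of $\ell$ when
integrated against $\Theta$. So it is enough to show that the other
factors are negligible.

Let $y=y_0$, and take $\xi=\ell$. On this line
$U\Phi/Z-M\ll\ell^Ce^{-(y_0+2\eta)\ell}$. In case (I) this comes from the
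support of $v$. In case (II) it comes from Lemma \ref{high} 2), from
$U=1+O(e^{-3\delta\ell^2})$, and from $1/Z-M\ll X^{2-\ell}$. Thus
\eqref{cauchy} is $O_A(\ell^Ce^{-\eta\ell}(1+|t|)^{-A})$.

Let $y=y_1$. Choose $H'\in[H/2,H]$ such that $\pm H'$ are at distance at
least $\varepsilon$ from $t$ and from all ordinates. This is possible by
\eqref{count}, since $\varepsilon\log H\to0$. Move the contour to the one
consisting of
\begin{itemize}
\item the segment $\Re w=-\varepsilon$, $|\Im w|\le H'$;
\item the two segments $\Im w=\pm H'$, $|\Re w|\le\varepsilon$;
\item the two half-lines $\Re w=\varepsilon$, $|\Im w|\ge H'$.
\end{itemize}
The only possible pole crossed is $w=z$, when $|t|<H'$, and its residue
is $F(z)$. On the new contour $|w-z|\ge\varepsilon$ and \eqref{lower}
applies.

On the first segment we have
$$
|U(w)e^{wy_1}|\ll e^{-2\delta\varepsilon\ell},\qquad
|\Phi(w)|\le\ell^Ce^{\delta\varepsilon\ell},\qquad
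|Z(w)|^{-1}\le e^{C(\log\ell)^2}.
$$
The product is $O(\exp(-\delta(\log\ell)^3+C(\log\ell)^2))$, which is
negligible. So is $M(w)e^{wy_1}$. On the rest of the contour
$|\Theta(w)|\ll e^{-|\Im w|/2}$ and $|\Im w|\ge\ell^4/2$, while the other
factors are at most $\exp(C(\log\ell)^3+C\log\ell\,\log|\Im w|)$. This
part is negligible too.

Now multiply by $Z(it)$, which has polynomial growth. For $|t|<H'$ we get
\eqref{quot}. For $|t|>H'$ there is no residue, and the main term of
\eqref{quot} is absorbed in the error term because of $\Theta$.
\end{proof}

\section{The Nyman--Beurling distance}\label{SNB}

For a function on the critical line we write
$$
\|F\|_*^2=\frac1{2\pi}\int_\R|F(\tfrac12+it)|^2\frac{dt}{\frac14+t^2},
$$
and we use the same notation in the variable $z=s-\frac12$. Let $d_N(L)$
be the infimum of $\|1-LD\|_*$ over the Dirichlet polynomials
$D(s)=\sum_{n\le N}a_nn^{-s}$.

\begin{The}\label{NB}
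For every $L$-function satisfying the Riemann hypothesis,
$$
\lim_{N\to\infty}d_N(L)^2\log N=\sum_\gamma\frac{m_\gamma^2}{|\rho|^2}.
$$
In particular this holds for $\zeta$ and for the Dirichlet $L$-functions.
\end{The}

The series converges by \eqref{count}. We denote its sum by $\Sigma$.

\subsection{The upper bound}

Take $\ell=\log N$ and $I=[0,\ell]$. Apply Lemma \ref{low} with
$b_{\gamma,j}=\ell^{-1/2}P_j(0)$, so that
$\sum_j|b_{\gamma,j}|^2=m_\gamma^2/\ell$. Then $U=1-\wh c$ vanishes to
order $m_\gamma$ at $i\gamma$ for $|\gamma|\le R$. We are in case (II) of
Proposition \ref{div}, with $x_1=(1-3\delta)\ell$. The resulting $g$ is
supported in $[\log X-2\eta,\log N]$. We set
\begin{equation}\label{D}
D(s)=M_X(s)+\sum_n n^{-1/2}g(\log n)\,n^{-s},
\end{equation}
a Dirichlet polynomial of length at most $N$.

We first compare the last sum with an integral. Put
$k(u)=g(\log u)u^{-1-it}$. Since $|g|+|g'|\ll\ell^5e^{x/4}$,
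$$
\Big|k(n)-\int_n^{n+1}k(u)\,du\Big|
\ll\ell^5n^{-3/4}\min\Big(1,\frac{1+|t|}n\Big)
\le\ell^5n^{-13/12}(1+|t|)^{1/3}.
$$
Only $n\gg X=\ell^{100}$ contribute. Summing, we get for all real $t$
$$
D(\tfrac12+it)=M(it)+\wh g(it)+O\big(\ell^{-3}(1+|t|)^{1/3}\big).
$$
By \eqref{lind}, $(1+|t|)^{1/3}Z(it)$ has finite norm $\|\cdot\|_*$.
Hence \eqref{quot} gives, with an error of norm $O(\ell^{-3})$,
\begin{equation}\label{decomp}
1-LD=\Theta\,\wh c+\Theta\,U(1-\Phi)+(1-\Theta)(1-ZM).
\end{equation}

We estimate the three terms, using $0\le\Theta(it)\le1$. By Lemma
\ref{low} 1) with $W(t)=(\frac14+t^2)^{-1}$,
$$
\|\wh c\,\|_*^2\le\big((1+C_LR^{-1/5})\,\Sigma+o(1)\big)/\ell .
$$
By Lemma \ref{low} 2), $U(it)$ is bounded, and $|U(it)|\le2$ for
$|t|\ge R$. So Lemma \ref{high} 3) gives
$$
\|U(1-\Phi)\|_*^2\le\frac{C_L}{\delta\ell}\sum_{|j|\ge R-1}|j|^{-3/2}
+o(1/\ell)\le\frac{C_LR^{-1/4}+o(1)}{\ell}.
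$$
Finally $1-\Theta(it)\le\min(1,t^2/T^2)$, so that \eqref{lind} gives, for
$\theta$ small enough,
$$
\|(1-\Theta)(1-ZM)\|_*^2\ll X^\theta T^{\theta-1}\ll\ell^{-3/2}.
$$
Therefore
$$
\limsup_{N\to\infty}d_N(L)\sqrt{\log N}\le
\big((1+C_LR^{-1/5})\Sigma\big)^{1/2}+C_LR^{-1/8}.
$$
Letting $R\to\infty$ proves the upper bound.

\subsection{The lower bound}

For $\zeta$ this is Burnol's theorem \cite{Bu}, which de Roton \cite{Ro}
extended to the Selberg class. Under the Riemann hypothesis there is a
short proof, which we include.

Let $D$ have length $N$ and $\|1-LD\|_*\le1$. By \eqref{lind} the function
$$
F(s)=s^{-1}(1-1/s)^r\big(1-L(s)D(s)\big)
$$
belongs to the Hardy space of $\Re s>\frac12$. So
$F(\frac12+z)=\wh f(z)$ with $f\in L^2(0,\infty)$ and
$\|f\|=\|1-LD\|_*$.

Fix $0<\theta<\frac14$. On $\Re s=\frac12+\theta$ we have
$F(s)\ll_\theta1$, hence $D(s)\ll_\theta|s|^2$ by \eqref{lind}. The
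function $N^sD(s)/(s-2)^2$ is bounded to the left of this line. The
Phragm\'en--Lindel\"of principle then gives
$D(s)\ll_\theta N^{1/4+\theta}|s|^2$ on $\Re s=\frac14$.

Let $\varrho\ge0$ be smooth, supported in $(0,\eta)$, with
$\int\varrho=1$, and let $f_1=f*\varrho$. Inversion along
$\Re s=\frac14$ shows that $f_1(x)\ll N^{1/4+\theta}e^{-x/4}$. Take now
$\ell=(1+8\theta)\log N$ and $I=[0,\ell]$. The part $x>\ell$ of the
integral $\langle f_1,e_{\gamma,j}\rangle$ is then negligible.

At $\rho$, the derivatives of $F$ of order less than $m_\gamma$ are those
of $s^{-1}(1-1/s)^r$, whatever $D$ may be. Consequently
$$
\int_If_1\,\overline{e_{\gamma,j}}\,dx=\ell^{-1/2}P_j(0)\,
\wh\varrho(i\gamma)\,\rho^{-1}(1-1/\rho)^r+O(\ell^{-3/2}).
$$
Since $|1-1/\rho|=1$, Bessel's inequality yields
$$
\|f\|^2\ge\|f_1\|^2\ge\frac{1-o(1)}{\ell}\sum_{|\gamma|\le R}
\frac{m_\gamma^2\,|\wh\varrho(i\gamma)|^2}{|\rho|^2},
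$$
uniformly in $D$. We let $\theta$ and $\eta$ tend to $0$, and then
$R\to\infty$. This completes the proof of Theorem \ref{NB}. \qed

\medskip

For $\zeta$ one has $\sum m_\gamma|\rho|^{-2}=2+\gamma_E-\log4\pi$, where
$\gamma_E$ is Euler's constant. This settles the status of the numerical
form of the conjecture of \cite{BBLS}.

\begin{Cor}
The limit of $d_N^2\log N$ exists and is at least $2+\gamma_E-\log4\pi$.
Equality holds if and only if all the zeros of $\zeta$ are simple.
\end{Cor}

\section{The global trace formula}\label{Strace}

We first isolate the properties of a cutoff which imply the trace
formula, and then check them for the prolate functions. We work in the
variable $x=-\log u$ and put $a=\log\Lambda$. In this section $L$ is
entire or equal to $\zeta$. The summation map is
$$
E\varphi(x)=\sum_n\lambda(n)n^{-1/2}\varphi(x-\log n),\qquad
\wh{E\varphi}=Z\,\wh\varphi ,
$$
and $V(h)$ denotes convolution by $h$ in $L^2(\R)$.

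\subsection{Admissible cutoffs}

\begin{Def}\label{adm}
An \emph{admissible cutoff} consists of finite dimensional subspaces
$\cE_\Lambda$ and $\cE^\vee_\Lambda$ of $L^2(\R)$, attached to $L$ and
$L^\vee$, with the following properties and those obtained by exchanging
$L$ and $L^\vee$. Here $\xi>0$ and $j_0$ are fixed.
\begin{itemize}
\item[(a)] Each $f\in\cE_\Lambda$ vanishes for $x<-a$ and satisfies
$e^{\xi x}f\in L^2$. Its transform vanishes to order $m_\gamma$ at every
$i\gamma$.
\item[(b)] Let $\eta>0$, and let $v$ be smooth and supported in
$[x_0,x_0+1]$ with $x_0\ge a+\eta$. Then for $f\in\cE_\Lambda$
$$
|\langle f,v\rangle|\ll_\eta
\Lambda^{-1}e^{-\xi(x_0-a)}\|f\|\,\|v\|_{C^{j_0}}.
$$
\item[(c)] Let $\eta,\theta>0$, and let $\varphi$ be smooth and supported
in $[-a+\eta,(1-\theta)a]$, with
$\|\varphi^{(j)}\|_\infty\le\exp(C_j(\log a)^3)$ for all $j$. If
$L=\zeta$, assume also $\wh\varphi(\frac12)=0$. Then $E\varphi$ is within
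$O(\Lambda^{-1})$ of $\cE_\Lambda$, and $x\mapsto E\varphi(-x)$ is within
$O(\Lambda^{-1})$ of $\cE^\vee_\Lambda$. The constants depend only on
$\eta$, $\theta$ and the $C_j$.
\end{itemize}
\end{Def}

\begin{The}\label{absorb}
Let $Q$ be the orthogonal projection on $\cE_\Lambda$, for an admissible
cutoff. For $h\in C_c^\infty(\R)$ one has, as $\Lambda\to\infty$,
$$
\Trace(Q\,V(h))=2h(0)\log\Lambda-\sum_\gamma m_\gamma\wh h(i\gamma)+o(1).
$$
\end{The}

\begin{proof}
Every such $h$ is a finite sum of convolutions of elements of
$C_c^\infty(\R)$ \cite{DM}. By polarization we may take $h=k*k^*$, where
$k^*(x)=\overline{k(-x)}$. With $k_y(x)=k(x-y)$ we have
$$
\Trace(Q\,V(h))=\int\|Qk_y\|^2dy,\qquad h(0)=\|k\|^2,\qquad
\wh h(i\gamma)=|\wh k(i\gamma)|^2.
$$
Take $I=[-a,a]$ and $\ell=2a$, and put
$\Sigma_R=\sum_{|\gamma|\le R}m_\gamma|\wh k(i\gamma)|^2$.

Let $\sigma_\pm$ be even smooth functions with values in $[0,1]$ and
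derivatives bounded independently of $a$. We ask that $\sigma_+$ be $1$
for $|x|\le a+\eta$ and $0$ for $|x|\ge a+2\eta$, and that $\sigma_-$ be
$1$ for $|x|\le a-4\eta$ and $0$ for $|x|\ge a-3\eta$. If $\sigma$ is
$\sigma_+^2$ or $\sigma_-$, then $\sigma e_{\gamma,j}$ is within $o(1)$ of
the unit vector $1_Ie_{\gamma,j}$, whose Fourier transform concentrates
at $\gamma$. Hence
\begin{equation}\label{mean}
\sum_{\gamma,j}\int|\langle k_y,\sigma e_{\gamma,j}\rangle|^2dy
=\sum_{\gamma,j}\|k^**(\sigma e_{\gamma,j})\|^2\longrightarrow\Sigma_R .
\end{equation}

\emph{Upper bound.} By (a), (b) and a partition of unity,
$\int\|Q(1-\sigma_+)k_y\|^2dy\ll\Lambda^{-2}$. So we may replace $k_y$ by
$\sigma_+k_y$, with an error $o(1)$. For $f\in\cE_\Lambda$, (a) gives
$$
\langle f,\sigma_+e_{\gamma,j}\rangle
=-\langle f,(1-\sigma_+)e_{\gamma,j}\rangle ,
$$
so that $\|Q\sigma_+e_{\gamma,j}\|\ll\Lambda^{-1}$ by (b). The vectors
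$(1-Q)\sigma_+e_{\gamma,j}$ are thus orthonormal up to $o(1)$. Bessel's
inequality gives, for every $v\in L^2(\R)$,
$$
\|Qv\|^2\le(1+O(\Lambda^{-1}))\|v\|^2
-(1-o(1))\sum_{\gamma,j}|\langle v,\sigma_+e_{\gamma,j}\rangle|^2 .
$$
Take $v=\sigma_+k_y$ and integrate over $y$. By \eqref{mean},
\begin{equation}\label{up}
\Trace(Q\,V(h))\le(2a+4\eta)\|k\|^2-\Sigma_R+o(1).
\end{equation}

\emph{Lower bound.} Let $J=[-a-C,a+C]$ contain all $y$ for which the
support of $k_y$ meets $I$. For $y\in J$ put $v_y=\sigma_-k_y$ and
$b_{\gamma,j}(y)=\langle v_y,e_{\gamma,j}\rangle$. Thus
$|b(y)|\ll\ell^{-1/2}$. We claim that there is $f_y\in\cE_\Lambda$ such
that $r_y=v_y-f_y$ satisfies
\begin{equation}\label{claim}
\|r_y\|\le(1+C_LR^{-1/5})|b(y)|+(C_1R^{-1}+o(1))\,\ell^{-1/2},
\end{equation}
uniformly in $y$, where $C_1$ depends only on $L$, $k$ and $\eta$.

Suppose first that $y\le0$. Let $c$ be given by Lemma \ref{low} for
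$b=b(y)$. The function $v=v_y-c$ is supported in
$[-a+3\eta,\,a-3\delta\ell]$, and $U=\wh v$ vanishes to order $m_\gamma$
at $i\gamma$ for $|\gamma|\le R$. Apply case (I) of Proposition
\ref{div}. If $L$ is entire, put $\varphi=g$. If $L=\zeta$, apply the
proposition to $(z-\frac12)\zeta(\frac12+z)$ and put $\varphi=g'-g/2$.

In both cases $\varphi$ satisfies the hypotheses of (c) with
$\theta=\delta$. Up to an error of negligible $L^2$ norm on the imaginary
axis,
$$
\wh v_y-\wh{E\varphi}=\wh c+\Theta\,U(1-\Phi)+U(1-\Theta).
$$
The first term is bounded by Lemma \ref{low} 1) with $W=1$. The function
$U(it)$ is bounded. For $|t|\ge R$ it is at most $C_2|t|^{-2}$, with $C_2$
depending only on $k$ and $\eta$. By Lemma \ref{high} 3) the second term
therefore has norm at most $(C_1R^{-1}+o(1))\ell^{-1/2}$. The third has
norm $O(T^{-3/2})$. Now (c) gives \eqref{claim}.

If $y>0$ we apply the same construction to $v_y(-x)$ and $L^\vee$, whose
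ordinates are the $-\gamma$. The numbers $|b_{\gamma,j}(y)|$ are
unchanged, and the second assertion of (c) gives \eqref{claim}.

We may take $f_y=Qv_y$, since this minimizes $\|r_y\|$. Then
\begin{align*}
\|Qk_y\|^2&\ge\|k_y\|^2-\|k_y-f_y\|^2\\
&=\|k_y\|^2-\|(1-\sigma_-)k_y\|^2-\|r_y\|^2
-2\Re\langle(1-\sigma_-)k_y,r_y\rangle .
\end{align*}
Integrate over $J$. The first two terms give at least
$(2a-8\eta)\|k\|^2$. The last is $O(\ell^{-1/2})$ and vanishes outside a
subset of $J$ of bounded measure. By \eqref{claim}, \eqref{mean} and
Minkowski's inequality we obtain
\begin{equation}\label{down}
\Trace(Q\,V(h))\ge(2a-8\eta)\|k\|^2
-\big((1+C_LR^{-1/5})\Sigma_R^{1/2}+C_1R^{-1}\big)^2-o(1).
\end{equation}
In \eqref{up} and \eqref{down} we let $\Lambda\to\infty$, then
$R\to\infty$, and then $\eta\to0$.
\end{proof}

\begin{Rem}
The multiplicities in Theorems \ref{NB} and \ref{absorb} come from the
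same function $\sum_{j<m}P_j^2$. The distance $d_N$ sees its value $m^2$
at the edge of the window. The trace sees its mean value $m$.
\end{Rem}

\subsection{The prolate cutoff}

Let $\chi$ be a primitive character of conductor $q\ge1$, and let
$L(s)=L(s,\chi)$. For a function $\psi$ on $\R$ of parity $\chi(-1)$ put
$$
E_\chi\psi(u)=u^{1/2}\sum_{n\ge1}\chi(n)\psi(nu),\qquad
\F\psi(u')=q^{-1/2}\int\psi(u)e^{-2\pi iuu'/q}du .
$$
In the variable $x=-\log u$ the function $E_\chi\psi$ is $E\varphi$, where
$\varphi(x)=u^{1/2}\psi(u)$. For Schwartz functions, subject to
$\psi(0)=\int\psi=0$ if $q=1$, the Poisson formula reads
\begin{equation}\label{poisson}
E_\chi\psi(u)=\epsilon_\chi\,E_{\bar\chi}(\F\psi)(1/u),\qquad
|\epsilon_\chi|=1 .
\end{equation}

Put $\Omega=2\pi\Lambda^2/q$ and $y=u/\Lambda$. The prolate functions
$\psi_n$ are the bounded solutions on $[-\Lambda,\Lambda]$ of
\begin{equation}\label{ode}
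\cT\psi_n=(\nu_n-y^2)\psi_n,\qquad
\cT=-\Omega^{-2}\partial_y(1-y^2)\partial_y,
\end{equation}
normalized in $L^2(du)$ and extended by zero. They form an orthonormal
basis of $L^2[-\Lambda,\Lambda]$, and $\psi_n$ has parity $(-1)^n$. The
function $\F\psi_n$ is an entire solution of \eqref{ode}. On
$[-\Lambda,\Lambda]$ it equals $\psi_n$ times a constant of modulus at
most $1$ \cite{SP}.

By the min-max principle $\Omega^2\nu_n$ increases with $\Omega$ and lies
between $n(n+1)$ and $n(n+1)+\Omega^2$. Osipov \cite{Os} proved that, for
$n\ge2$, one has $\nu_n<1$ if $n\le2\Omega/\pi-1$, and $\nu_n>1$ if
$n\ge2\Omega/\pi$. Applying the first assertion with $\Omega+\pi$ in place
of $\Omega$, we get
\begin{equation}\label{osipov}
\nu_n<(1+\pi/\Omega)^2\quad(n\le4\Lambda^2/q),\qquad
\nu_n>1\quad(n>4\Lambda^2/q).
\end{equation}

\begin{Def}
Let $B_{\Lambda,\chi}$ be the span of the $\psi_n$ of parity $\chi(-1)$
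with $n\le4\Lambda^2/q$. If $q=1$ we keep only the subspace where
$\psi(0)=\int\psi=0$.
\end{Def}

For $q=1$ this is the cutoff of \cite{Co}, \S VIII.

\begin{Pro}\label{prolate}
The spaces $E_\chi B_{\Lambda,\chi}$ and
$E_{\bar\chi}B_{\Lambda,\bar\chi}$ form an admissible cutoff.
\end{Pro}

\begin{proof}
We begin with three observations. First, integrating \eqref{ode} from an
endpoint gives
$\|\partial_y\psi_n\|_\infty\le\Omega^2(\nu_n+1)\|\psi_n\|_\infty$ on
$[-\Lambda,\Lambda]$. Since $\|\psi_n\|=1$, it follows that
\begin{equation}\label{poly}
\|\psi_n\|_{C^1[-\Lambda,\Lambda]}\ll(\Lambda(n+1))^C .
\end{equation}
Second, let $\psi$ be integrable and of bounded variation on
$(0,\infty)$, with integral zero if $q=1$. Summation by parts, or
comparison with the integral when $q=1$, gives
\begin{equation}\label{BV}
|E_\chi\psi(u)|\ll u^{1/2}\,{\rm Var}(\psi).
\end{equation}
Third, let $\tau$ be smooth, with compact support on which
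$y^2\ne\nu_n$. Then \eqref{ode} gives, for every $j$,
\begin{equation}\label{parts}
\langle\F\psi_n,\tau\rangle
=\big\langle\F\psi_n,(\cT\circ(\nu_n-y^2)^{-1})^j\tau\big\rangle .
\end{equation}
The same holds for $\psi_n$ if $\tau$ is supported in
$(-\Lambda,\Lambda)$.

\smallskip

(a) Let $f=E_\chi\psi$ with $\psi\in B_{\Lambda,\chi}$. Then $f$ vanishes
for $u>\Lambda$ and is $O(u^{1/2})$ by \eqref{BV}. By analytic
continuation its transform is $L(s,\chi)\int_0^\Lambda\psi(u)u^{s-1}du$
for $\Re s>0$. This proves (a).

\smallskip

(b) We first show that $\|\psi\|\ll\Lambda^C\|f\|$. By \eqref{poly} there
is $u_0=\Lambda^{-C}$ such that at most half of the square norm of $\psi$
lies in $|u|<u_0$. For $u\ge u_0$ we use
$$
u^{1/2}\psi(u)=\sum_{n\le\Lambda/u_0}\mu(n)\chi(n)n^{-1/2}\,
(E_\chi\psi)(nu),
$$
which gives the assertion.

The multiplicative convolution of $\psi$ with a smooth function of
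compact support is a Schwartz function, to which \eqref{poisson} applies.
So, for $v$ as in (b),
$$
\langle f,v\rangle=\epsilon_\chi\sum_{m\ge1}\bar\chi(m)m^{-1/2}
\langle\F\psi,\tau_m\rangle,\qquad
\tau_m(u)=1_{u>0}\,u^{-1/2}v(\log(u/m)).
$$
The function $\tau_m$ is supported where $Y\le y\le eY$, with
$Y=me^{x_0}/\Lambda\ge e^\eta$. For $n\le4\Lambda^2/q$ we have there
$y^2-\nu_n\gg_\eta Y^2$, by \eqref{osipov}. Each application of
$\cT\circ(\nu_n-y^2)^{-1}$ therefore gains a factor $(\Omega Y)^{-2}$.
By \eqref{parts},
$$
\langle\F\psi_n,\tau_m\rangle\ll_{\eta,j}
(\Lambda me^{x_0})^{-2j}\|v\|_{C^{2j}}.
$$
We sum over $m$ and $n$ and take $j$ large. This proves (b).

\smallskip

(c) We may assume $\theta<1$. The function $\psi$ of parity $\chi(-1)$
which corresponds to $\varphi$ is smooth and satisfies
\begin{equation}\label{inside}
{\rm supp}\,\psi\subset\{|u|\le e^{-\eta}\Lambda\},\qquad
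\|\psi^{(j)}\|_\infty\ll_j\Lambda^{1+(1-\theta)j}.
\end{equation}
Let $n>4\Lambda^2/q$. Then $\nu_n-y^2\gg_\eta\nu_n$ on the support of
$\psi$, and each application of $\cT\circ(\nu_n-y^2)^{-1}$ gains a factor
$\Lambda^{-2\theta}\nu_n^{-1}$. Since $\nu_n\ge\max(1,n^2/\Omega^2)$, we
get $\langle\psi_n,\psi\rangle\ll_A(\Lambda n)^{-A}$ for every $A$. The
same bound holds for $\langle\psi_n,\F\psi\rangle$, because $\F\psi_n$ is
a multiple of $\psi_n$ on the support of $\psi$.

Moreover, by \eqref{inside}, $\F\psi$ and its derivative are
$O_A(|u|^{-A})$ for $|u|\ge\Lambda$. In view of \eqref{poly}, each of
$\psi$ and $\F\psi$ differs from its projection on the span of the
$\psi_n$, $n\le4\Lambda^2/q$, by a function of variation
$O_A(\Lambda^{-A})$, which is $O_A(|u|^{-A})$ for $|u|>\Lambda$.

If $q=1$, both $\psi$ and $\F\psi$ vanish at $0$ and have integral zero.
Their projections satisfy these two conditions up to
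$O_A(\Lambda^{-A})$. To restore them exactly, take two fixed even test
functions on which the value at $0$ and the integral are independent.
They satisfy \eqref{inside}, so that the same is true of their
projections, with a determinant bounded away from zero. We subtract a
combination of these projections, with coefficients $O_A(\Lambda^{-A})$.

By \eqref{BV}, $E_\chi\psi$ is now within $O(\Lambda^{-1})$ of
$E_\chi B_{\Lambda,\chi}$, and $E_{\bar\chi}\F\psi$ is within
$O(\Lambda^{-1})$ of $E_{\bar\chi}B_{\Lambda,\bar\chi}$. Together with
\eqref{poisson} this proves (c).
\end{proof}

\subsection{The adele class space of $\Q$}

Let $C_\Q=\wh\Z^*\times\R_+^*$ be the idele class group, with its Haar
measure normalized by giving $\wh\Z^*$ mass one. The Hilbert space
$L^2(X)_0$ of \cite{Co} is identified with $L^2(C_\Q)$ by the map
$$
f\mapsto|g|^{1/2}\sum_{k\in\Q^*}f(kg),
$$
defined on the functions on adeles with $f(0)=\int f=0$. The scaling
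action becomes $(\vartheta(g)\xi)(g')=|g|^{1/2}\xi(g^{-1}g')$.

For a primitive $\chi$, let $1_\chi$ be the function on finite adeles
equal to $\chi(x\bmod q)$ on $\wh\Z$ and to $0$ elsewhere. The image of
$\psi\otimes1_\chi$ is $2\,\chi\otimes E_\chi\psi$. We let $Q_\Lambda$ be
the orthogonal projection on the sum, over all primitive $\chi$, of the
images of $B_{\Lambda,\chi}\otimes1_\chi$.

\begin{The}\label{global}
Let $h$ be a Bruhat--Schwartz function with compact support on $C_\Q$.
As $\Lambda\to\infty$,
$$
\Trace(Q_\Lambda\vartheta(h))=2h(1)\log\Lambda-\wh h(0)-\wh h(1)
+\sum_v\int'_{\Q_v^*}\frac{h(u^{-1})}{|1-u|}\,d^*u+o(1).
$$
Here $\wh h(s)=\int h(g)|g|^sd^*g$, and the principal values are those of
\cite{CCM}, \S5.2.
\end{The}

\begin{proof}
The operator $\vartheta(h)$ vanishes on all but finitely many components
$\chi\otimes L^2(\R_+^*)$. On each of these it is convolution by
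$$
h_\chi(u)=u^{1/2}\int_{\wh\Z^*}h(k,u)\bar\chi(k)\,dk ,
$$
and the values of the $h_\chi$ at $u=1$ add up to $h(1)$. By Theorem
\ref{RH}, Proposition \ref{prolate} and Theorem \ref{absorb},
$$
\Trace(Q_\Lambda\vartheta(h))=2h(1)\log\Lambda
-\sum_\chi\sum_{L(\rho,\chi)=0}m_\rho
\int h_\chi(u)u^{\rho-1/2}d^*u+o(1),
$$
where $\rho$ runs over the nontrivial zeros. The double sum is the trace
of $h$ on the cokernel $H^1$ (\cite{CCM}, \S5.1). By Weil's explicit
formula, in the form of \cite{CCM}, \S5.2, it equals
$$
\wh h(0)+\wh h(1)-\sum_v\int'_{\Q_v^*}\frac{h(u^{-1})}{|1-u|}\,d^*u .
\qedhere
$$
\end{proof}

\begin{Rem}
The terms $\wh h(0)$ and $\wh h(1)$ account for the two dimensions
removed by the conditions $f(0)=\int f=0$. The proof of Proposition
\ref{prolate} does not use the Riemann hypothesis, and neither does
\eqref{up} once the term $\Sigma_R$ is dropped. So the formula of Theorem
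\ref{global} implies in turn the positivity of Weil's distribution. This
completes, for $\Q$, the equivalence stated in \cite{Co}.
\end{Rem}

\section{The $L$-functions of motives}\label{Smot}

Let $Y$ be a smooth projective variety over a number field. Suppose that
$L(H^m(Y),s+m/2)$ is an $L$-function in the sense of \S\ref{prelim} and
satisfies the Riemann hypothesis. Then Theorem \ref{NB} applies to it.
For the trace formula we need a cutoff which does not rely on a
differential operator. We construct one for every entire $L$.

The functional equation reads $Z(-z)=\Upsilon(z)Z^\vee(z)$, where
$$
\Upsilon(z)=\epsilon\,L_\infty^\vee(\tfrac12+z)/L_\infty(\tfrac12-z).
$$
This function has modulus one on the imaginary axis. Its poles have
bounded imaginary part and real part at most $-\frac12$, and
$\Upsilon(z)\ll|t|^{d\,\Re z}$ in vertical strips for large $|t|$. Define
a unitary operator $\F$ of $L^2(\R)$ by
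$$
\wh{\F\varphi}(z)=\Upsilon(z)\wh\varphi(-z).
$$
Then $E\varphi(-x)=E^\vee\F\varphi(x)$, and the operator attached to
$L^\vee$ is $\F^{-1}$. Let $P$ be multiplication by the characteristic
function of $[-a,\infty)$, and put $K=P\,\F P$. Given $A_0$, let
$B_\Lambda$ and $B^\vee_\Lambda$ be the spectral subspaces of $K^*K$ and
$KK^*$ for the interval $[1-\Lambda^{-A_0},1]$.

\begin{Pro}\label{general}
If $L$ is entire and $A_0$ is large enough, then $EB_\Lambda$ and
$E^\vee B_\Lambda^\vee$ form an admissible cutoff.
\end{Pro}

\begin{proof}
In this proof the exponents $C$ do not depend on $A_0$. The kernel of
$\F$ is $\mathcal J(x+x')$, where
$\mathcal J(x)=\frac1{2\pi i}\int\Upsilon(z)e^{zx}dz$. The contour follows
$\Re z=-\frac14$ past the poles and $\Re z=-3$ for large $|t|$. Hence
$|\mathcal J|+|\mathcal J'|\ll\Lambda^6e^{-x/4}$ for $x\ge-2a$.

So $K$ is a Hilbert--Schmidt operator and $B_\Lambda$ is finite
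dimensional. Each $\varphi\in B_\Lambda$ is the image under $K^*$ of a
vector of norm at most $2\|\varphi\|$. Therefore
\begin{equation}\label{reg}
|\varphi(x)|+|\varphi'(x)|\ll\Lambda^7e^{-x/4}\|\varphi\|\qquad(x\ge-a).
\end{equation}
In particular
$e^{-az}\wh\varphi(z)\ll\Lambda^C\|\varphi\|/(1+|z|)$ for
$\Re z\ge-\frac18$.

Let $\xi_0=1/(8d)$. By \eqref{lind} and the functional equation,
$Z(z)\ll(1+|t|)^{1/4}$ for $\Re z\ge-\xi_0$. The Paley--Wiener theorem
shows that $f=E\varphi$ satisfies (a), with
$\|e^{\xi_0x}f\|\ll\Lambda^C\|\varphi\|$.

By \eqref{reg}, at least half of the square norm of $\varphi$ lies in
$x\le30a$. The inversion formula
$\varphi(x)=\sum\mu_L(n)n^{-1/2}f(x-\log n)$ then gives
$\|\varphi\|\ll\Lambda^C\|f\|$. For $v$ as in (b) we have
$$
\langle f,v\rangle=\langle\F\varphi,\,(Ev)(-\,\cdot\,)\rangle ,
$$
where $Ev$ is supported in $x>a$ and $\|Ev\|\ll\|v\|_{C^1}$. Since
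$\|(1-P)\F\varphi\|^2\le\Lambda^{-A_0}\|\varphi\|^2$, we obtain
$$
|\langle f,v\rangle|\ll\Lambda^C\min\big(\Lambda^{-A_0/2},
e^{-\xi_0x_0}\big)\|f\|\,\|v\|_{C^1}.
$$
The minimum is at most the geometric mean. This gives (b) with
$\xi=\xi_0/2$, for $A_0$ large.

Now let $\varphi$ be as in (c). Moving the line of integration in the
inversion formula for $\F\varphi$ to $\Re z=A$ gives
$\F\varphi(x)\ll_A\Lambda\,e^{A(x+(1-\theta)a)}$. Thus
$\|(1-P)\F\varphi\|\ll_A\Lambda^{-A}$ for every $A$. Let $\varphi_0$ be
the projection of $\varphi$ on $B_\Lambda$. By the spectral theorem,
$\varphi-\varphi_0$ has norm $O_A(\Lambda^{-A})$. So does
$\F\varphi-K\varphi_0$, and $K\varphi_0\in B_\Lambda^\vee$.

The transforms of these two differences are $O(\Lambda^C/(1+|t|))$ on the
imaginary axis, where $Z$ and $Z^\vee$ are $O((1+|t|)^{1/4})$. Splitting
the integral over $t$ at $|t|=\Lambda^{4C+4}$ shows that their images
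under $E$ and $E^\vee$ have norm $O(\Lambda^{-1})$. This proves (c).
\end{proof}

Theorem \ref{absorb} and the explicit formula now give the following.

\begin{The}
Let $L$ be an entire $L$-function satisfying the Riemann hypothesis, and
let $Q_\Lambda$ be the projection on $EB_\Lambda$, with $A_0$ as in
Proposition \ref{general}. For $h\in C_c^\infty(\R)$,
$$
\Trace(Q_\Lambda V(h))=2h(0)\log\Lambda-\sum_v\frac1\pi\int_\R\wh h(it)\,
\frac d{dt}\Im\log L_v(\tfrac12+it)\,dt+o(1),
$$
where $v$ runs over the primes and $\infty$. The sum over $v$ equals
$\sum_\gamma m_\gamma\wh h(i\gamma)$.
\end{The}

Only finitely many primes contribute. For a motive, the term $v=\infty$
is, apart from a constant multiple of $h(0)$, the sum of the Lefschetz
integrals over the local Weil groups computed in \cite{CCM},
\S\S7.2--7.3. The zeros thus appear as an absorption spectrum, each with
its full multiplicity. For $H^1$ of an elliptic curve over $\Q$ the
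analytic properties required in \S\ref{prelim} follow from modularity, and
the Riemann hypothesis for the curve is the only assumption.

\end{document}
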